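# Deciding Regularity of Deterministic Pushdown Processes on Infinite Words

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is decidable, in elementary time, whether a deterministic pushdown automaton on infinite words accepts an ω-regular language. This answers a question raised by Cohen and Gold in 1978. The result covers Büchi, parity, Muller and stair conditions, and therefore also nondeterministic visibly pushdown automata. We treat configurations as resumptions and repeated stack segments as guarded corecursive equations. Under a liveness condition such equations can have many solutions. We restore uniqueness by means of an invariant that is extracted from single loops of the automaton and takes a bounded number of values. A worked example shows why the invariant is needed.

## 1 Introduction

Reactive programs run forever, and their specifications typically say which events must recur. A deterministic recursive program over finite data, together with such a condition, is a deterministic pushdown automaton on infinite words. A basic question about this model is whether the stack is needed, that is, whether a finite automaton accepts the same language. For finite words, Stearns [14] proved this *regularity problem* decidable, and Valiant [15] obtained a doubly exponential bound on the finite automaton. Cohen and Gold [4] raised the problem for infinite words. Löding and Repke [11] solved it for *weak* automata, whose runs switch between accepting and rejecting states only finitely often. To our knowledge, it has remained open already for Büchi acceptance; see the survey [9].

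There are two obstacles to extending the classical argument. A language of infinite words can have finitely many residuals without being regular. Moreover, equivalence of configurations, which is decidable over finite words [13], becomes undecidable even for deterministic Büchi one-counter automata [2].

The aim of this paper is to solve the problem in general. Our argument has a parallel in the treatment of processes by Goncharov and Schröder [8]. There, processes are resumptions composed by monadic binding, and guarded corecursive schemes reduce to a single loop and have *unique* solutions. For a pushdown automaton, binding is concatenation of stacks. If the language is regular, then a suitable repeatable stack segment yields a corecursive equation, which is solved both by the stack with the segment and by the stack without it. Uniqueness would allow us to delete the segment.

With liveness, uniqueness fails: the equation $x=\Sigma x$ is solved by every language that ignores finite prefixes. Our main technical result is that solutions are unique once their *signatures* are fixed. The signature of a residual records how it meets certain regular languages generated by single loops, and the number of signatures is bounded in terms of the automaton alone. This gives an elementary bound on an equivalent finite automaton whenever one exists. The decision procedure never has to compare two configurations.

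*Further related work.* The shortening of stacks in Lemma 14 follows the pattern of [14,15]. Stair conditions are due to Löding, Madhusudan and Serre [10]. Our ranks measure the alternating chains of Wagner [16], in an algebraic form similar to that of Carton and Perrin [3]. Passing to maximal components is inspired by canonical forms for finite ω-automata [1,6]. What we add is that a deterministic pushdown automaton exhibits these components exactly, at every level of nesting. Beyond first-order recursion, even equality of the generated trees is undecidable [17].

## 2 Pushdown Processes and Resumptions

We first fix the model and recall the results that we use. For a language $K$ of finite or infinite words over $\Sigma$, the language $K\cdot w=\{w'\mid ww'\in K\}$ is a *residual* of $K$.

**Definition 1 (Machines).** A *machine* consists of finite sets $Q$ of states and $\Gamma$ of stack symbols, an initial *head* in $Q\Gamma$, a finite set of *rules*
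$$q\gamma\xrightarrow{a}q'\alpha\qquad(a\in\Sigma\cup\{\varepsilon\},\ \alpha\in\Gamma^*,\ |\alpha|\le 2),$$
and a family $\mathcal F$ of sets of rules. Each head $q\gamma$ has at most one rule for each $a$, and a head with an $\varepsilon$-rule has no other rule.

A *configuration* $qW\in Q\Gamma^*$ has *height* $|W|$, and rules rewrite its head. A *run* is a finite or infinite sequence of such steps. Its *label* is the word it reads. A step is a *stair* if no later configuration of the run is lower than the one in which the step starts. A run is *accepting* if its label is infinite and the set of rules used in infinitely many stairs belongs to $\mathcal F$.

We write $L(c)$ for the set of labels of accepting runs from $c$, and $L$ for the language of the initial head. Every infinite run has infinitely many stairs. Determinism gives the following property.

**(det)** If two runs start in the same configuration, and the label of the first is finite and a proper prefix of the label of the second, then the first is an initial segment of the second.

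Hence $c\xrightarrow{w}c'$ implies $L(c')=L(c)\cdot w$. In particular, languages of reachable configurations are residuals of $L$, and every nonempty residual arises in this way.

**Lemma 2.** *Suppose acceptance is instead given by a condition on two sets: the rules used infinitely often, and the rules used in infinitely many stairs. Then an equivalent machine can be constructed in elementary time.*

Our main result is as follows.

**Theorem 3 (Regularity).** *There is an elementary function $b$ such that, if a machine of size $n$ accepts an ω-regular language, then this language has a Büchi automaton with at most $b(n)$ states. One can decide in elementary time whether a machine accepts an ω-regular language, and construct such an automaton if it does.*

**Corollary 4.** *Regularity, and definability in linear temporal logic, are decidable for*

1. *deterministic pushdown ω-automata with $\varepsilon$-moves and Büchi, parity or Muller acceptance;*
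2. *nondeterministic visibly pushdown Büchi automata.*

All proofs are in the appendix. They use the following known facts, where DPDA means a deterministic pushdown automaton on finite words.

- **(F1)** If a DPDA of size $n$ accepts a regular language, then this language has at most $2^{2^{n^{O(1)}}}$ residuals [15].
- **(F2)** From a DPDA one can compute a DPDA for the prefixes of its language, as well as the set of heads that start an infinite $\varepsilon$-run [7]. These constructions are elementary.
- **(F3)** The ω-regular languages are closed under Boolean operations and have finitely many residuals. Each nonempty one contains an ultimately periodic word. For each of them there is a morphism $\eta$ from $\Sigma^*$ onto a finite monoid such that membership of $u_1u_2\cdots$, for nonempty words $u_i$, depends only on $\eta(u_1),\eta(u_2),\dots$ [12].
- **(F4)** In a finite monoid $S$, $s\in SstS$ implies $s\in stS$. If $\tau$ is an idempotent in the minimal ideal of a finite semigroup $T$, then $\tau T\tau$ is a group with identity $\tau$ [12].

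A configuration $c$ can be viewed as a resumption with results in $Q$. It reads input step by step, and it returns $q$ if it empties its stack in state $q$. We write $\operatorname{ex}(c)$ for the set of its possible results. Placing a stack word $V$ beneath $c$ is then binding; in the notation of [8],
$$cV=\mathsf{do}\ q\leftarrow c;\ qV .$$
The *exit relation* of $W\in\Gamma^*$ is $R_W=\{(q,q')\mid q'\in\operatorname{ex}(qW)\}$. Composing relations from left to right, we have $R_{WW'}=R_WR_{W'}$ and $\operatorname{ex}(cW)=\operatorname{ex}(c)R_W$.

**Lemma 5 (Binding).**

1. *$L(cV)=L(cV')$ iff $L(qV)=L(qV')$ for all $q\in\operatorname{ex}(c)$.*
2. *Let $L$ be ω-regular, and let $X\subseteq Q$ and $B\in\Gamma^*$ satisfy $XR_B=X$. Suppose $qB^iV$ is reachable for all $q\in X$ and $i\ge0$. Then there is $p\ge1$ such that $L(qB^{i+p}V)=L(qB^iV)$ for all these $q$ and $i$.*

Thus both $V$ and $BV$ provide solutions of the corecursive scheme
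$$x_q=\mathsf{do}\ q'\leftarrow qB^p;\ x_{q'}\qquad(q\in X).$$
The next two sections give a condition under which these solutions coincide.

## 3 Loops and Their Regular Cores

**Definition 6 (Loops).** A *loop* at a head $h$ is a finite run with nonempty label from $h$ to some configuration $hC$. Its *type* is $(R_C,\kappa)$, where $\kappa$ is the set of rules used in its stairs. We let $P_{h,\tau}$ be the set of prefixes of labels of loops at $h$ of type $\tau$.

A loop can be executed above any stack word, and it never goes below its initial height. Loops at $h$ can therefore be concatenated. Their types multiply according to
$$(R,\kappa)(R',\kappa')=(R'R,\ \kappa\cup\kappa'),$$
so that types form a finite semigroup. An infinite concatenation of loops of type $(R,\kappa)$ is accepting iff $\kappa\in\mathcal F$.

Types also control the nesting of loops.

**Lemma 7 (Insertion).** *Let $\ell_0$ and $\ell$ be loops at $h$ of the same idempotent type, and let $\lambda$ be a run from a head $h'$ to a configuration with head $h$. If $\lambda\ell_0\ell_0$ is an initial segment of a loop at $h'$ of type $\tau'$, then so is $\lambda\ell_0\ell$.*

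The languages $P_{h,\tau}$ need not be regular even when $L$ is, since a machine may perform checks that have no bearing on acceptance. We retain only certain residuals.

**Definition 8 (Cores).** A *core* is an infinite regular residual $G$ of some $P_{h,\tau}$ such that every $w\in G$ has an extension $ww'$ with $G\cdot ww'=G$.

Cores are prefix-closed, and nonempty residuals of cores are again cores.

**Lemma 9.** *The number $g$ of cores is bounded by an elementary function of the size of the machine.*

## 4 Signatures and Unique Solutions

Throughout this section, $L$ is ω-regular. Fix $\eta:\Sigma^*\to S$ as in (F3). By adjoining an identity, we can assume that only $\varepsilon$ is mapped to $1$. The residual $\rho\cdot w$ of a residual $\rho$ of $L$ depends only on $\rho$ and $\eta(w)$, so $S$ acts on the residuals of $L$. None of our bounds will depend on the size of $S$.

For $r\in S$, put
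$$F(r)=\{w\in\Sigma^*\mid r\in r\eta(w)S\}.$$
This is the set of words whose effect on $r$ can be undone. It is regular and prefix-closed, and $F(r)\cdot w=F(r\eta(w))$ for $w\in F(r)$.

**Definition 10 (Pairs).** A *pair* $\pi=(\rho,e)$ consists of a nonempty residual $\rho$ of $L$ and an idempotent $e\ne1$ with $\rho\cdot e=\rho$. Its *sign* is $+$ if $v^\omega\in\rho$ for the words $v$ with $\eta(v)=e$, and $-$ otherwise. Pairs are preordered by
$$(\rho',e')\preceq(\rho,e)\iff e=se't\ \text{ and }\ \rho\cdot s=\rho'\ \text{ for some } s,t\in S .$$
The *rank* of $\pi$ is the supremum of all $n$ for which there is a chain $\pi=\pi_0\preceq\dots\preceq\pi_n$ with alternating signs.

The pair $(\rho,e)$ is *realized* if there are a reachable configuration $hW$, a type $\tau$ and a word $u$ such that
$$L(hW)\cdot u=\rho\qquad\text{and}\qquad P_{h,\tau}\cdot u=F(e).$$

Intuitively, $\pi'\preceq\pi$ says that the cycle $\pi'$ can be traversed inside the cycle $\pi$. If $(\rho,e)$ is realized, then $F(e)$ is a core. The central step is to show that there are enough realized pairs.

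**Proposition 11 (Realization).** *For every pair $\pi$ there is a realized pair $\pi^*\succeq\pi$ of the same sign. If $\pi\preceq\pi'$ and $\pi'$ is realized, then one can choose $\pi^*\preceq\pi'$.*

**Theorem and Definition 12 (Signatures).** *All ranks are less than $g$. Define the* signature *$\sigma(\rho)$ of a residual $\rho$ of $L$ as the set of all triples*
$$\bigl(F(r),\ \operatorname{rank}\pi,\ \operatorname{sign}\pi\bigr)$$
*where $\pi=(\rho',e)$ is realized, $rS=eS$ and $\rho'\cdot r=\rho$. There are at most $2^{2g^2}$ signatures.*

*Moreover, let $v\neq\varepsilon$ and $\rho\cdot v=\rho$, and consider the triples $(G,n,s)\in\sigma(\rho)$ with $v^*\subseteq G$. Then $v^\omega\in\rho$ iff there are such triples and those with the largest $n$ have sign $+$.*

Signatures supply the information that a guarded equation leaves undetermined. Call $B\in\Gamma^*$ *unguarded at* $q$ if there is a run $qB\xrightarrow{\varepsilon}q$.

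**Theorem 13 (Unique solutions).** *Let $R_B$ be idempotent and $XR_B\subseteq X$. Let $V,V'$ be stack words such that, for every $q\in X$,*

1. *$L(qBV)=L(qV)$ and $L(qBV')=L(qV')$;*
2. *$L(qV)$ and $L(qV')$ are residuals of $L$ with the same signature;*
3. *$L(qV)=L(qV')$ if $B$ is unguarded at $q$.*

*Then $L(qV)=L(qV')$ for all $q\in X$.*

Since there are boundedly many signatures, every sufficiently high stack contains a segment that can be deleted.

**Lemma 14.** *Every nonempty residual of $L$ is the language of a reachable configuration whose height is bounded by an elementary function of the size of the machine.*

By Theorem 12, acceptance of $uv^\omega$ is determined by the way in which $u$ and $v$ act on the residuals of $L$ and on the cores. Lemmas 9 and 14 bound both sets, and this leads to Theorem 3.

## 5 Worked Example: A Phase Hidden in the Stack

Consider the machine with initial head $pZ$ and the following rules, where $\gamma\in\{B,Z\}$, $x\in\{a,b\}$ and $i\in\{0,1\}$:
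$$p\gamma\xrightarrow{a}pB\gamma,\qquad p\gamma\xrightarrow{\#}q\gamma,\qquad qB\xrightarrow{x}q,\qquad qZ\xrightarrow{\varepsilon}s_0Z,\qquad s_iZ\xrightarrow{x}s_{1-i}Z .$$
A run is accepting if it uses $s_0Z\xrightarrow{b}s_1Z$ in infinitely many stairs. Let $K_i\subseteq\{a,b\}^\omega$ consist of the words that have $b$ at infinitely many positions of parity $i$, counting from $0$. Then $L(qB^nZ)=K_{n\bmod 2}$, and
$$L=(aa)^*\#K_0\ \cup\ a(aa)^*\#K_1$$
is ω-regular.

The relation $R_B$ is idempotent, and $K_0$ and $K_1$ have the same finite prefixes. Both solve the guarded equation $x=\{a,b\}^2x$. Nevertheless, deleting a single $B$ changes the language.

Signatures detect this. Let $\eta$ be the syntactic morphism of $L$, with an identity adjoined. On $\{a,b\}^+$ it records the parity of the length and the parities of the positions of $b$. Let $G$ be the set of words over $\{a,b\}$ with no $b$ at an even position.

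- The loops at $s_0Z$ that use all four available rules realize the positive pair $(K_0,\eta(bb))$. It has rank $0$ and contributes $(\{a,b\}^*,0,+)$ to both $\sigma(K_0)$ and $\sigma(K_1)$.
- The loops that use all of these rules except $s_0Z\xrightarrow{b}s_1Z$ realize the negative pair $(K_0,\eta(ab))$. It has rank $1$ and contributes $(G,1,-)$ to $\sigma(K_0)$ and $(G\cdot a,1,-)$ to $\sigma(K_1)$.

The word $ba$ fixes both residuals, and $(ba)^*$ is contained in $G\cdot a$ but not in $G$. This reflects the fact that $(ba)^\omega\in K_0\setminus K_1$. The signatures alternate along the stack, so the proof of Lemma 14 deletes only blocks of even length from $qB^nZ$.

## 6 Conclusions and further work

We have shown that regularity is decidable for deterministic pushdown automata on infinite words. The proof rests on a uniqueness principle for guarded corecursive equations under liveness conditions, whose side condition is a finite invariant built from single loops.

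Our bound is a tower of exponentials of fixed height, which we have not tried to minimize. It remains to be seen whether the doubly exponential bound for finite words can be matched. The argument uses determinism in Lemma 5 and through (F1), so an extension to other effects, such as probabilistic branching, would need replacements for both.

## Appendix: Proof details

### Proof of Lemma 2

We add two sets of rules to the state. The set $N$ holds the rules used since the latest earlier configuration that is not higher than the current one. The set $K$ holds those used since the latest earlier configuration that is lower, or since the start if there is none. When a rule $\delta$ with right-hand side $q'\alpha$ is applied, they are updated as follows.

- If $|\alpha|=1$, put $N:=\{\delta\}$ and $K:=K\cup\{\delta\}$.
- If $|\alpha|=2$, save $K$ in the new top cell, and put $N:=K:=\{\delta\}$.
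- If $|\alpha|=0$, put $N:=K\cup\{\delta\}$ and then $K:=K'\cup N$, where $K'$ is the set saved in the removed cell.

A cell keeps its saved set until it is removed, and initially all sets are empty.

Suppose two consecutive stairs start at times $i<j$. The configuration at time $i$ is not higher than that at time $j$, and all configurations strictly between them are higher than the latter. So at time $j$, the set $N$ consists of the rules used between $i$ and $j$. The rules used infinitely often are therefore the members of those sets $N$ that occur at infinitely many stairs. The given condition is thus a condition on the stairs of the new machine. ∎

### Proof of Lemma 5

(1) If $c\xrightarrow{w}q$, then $L(qV)=L(cV)\cdot w$, and likewise for $V'$. This proves "only if". For the converse, take an accepting run from $cV$. If it never reaches height $|V|$, it is also an accepting run above $V'$. Otherwise it first reaches this height in some $qV$ with $q\in\operatorname{ex}(c)$, and the rest of its label lies in $L(qV)=L(qV')$. Hence $L(cV)\subseteq L(cV')$, and the other inclusion is symmetric.

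(2) Put $t_i=(L(qB^iV))_{q\in X}$. Since $\bigcup_{q\in X}\operatorname{ex}(qB)=X$, part (1) shows that $t_{i+1}=t_{j+1}$ iff $t_i=t_j$. The $t_i$ are tuples of residuals of $L$, so $t_i=t_{i+p}$ for some $i$ and some $p\geq1$. The equality then holds for all $i$. ∎

### Proof of Lemma 7

Let $\ell_0$ and $\ell$ end in $hC_0$ and $hC$, respectively. The words $C_0$, $C$, $C_0C$ and $CC_0$ all have the same exit relation. Let $\lambda$ end in $hW$, and let $\lambda\ell_0\ell_0\mu$ be a loop of type $\tau'$. The run $\mu$ starts in $hC_0C_0W$. There are two cases.

(i) Suppose $\mu$ stays strictly above height $|C_0W|$. Then $\ell_0\mu$ is a run from $h$ to some $h'Z$, executed above $C_0W$. So $\lambda\ell_0\ell\ell_0\mu$ is a loop ending in $h'ZCC_0W$, and $R_{ZCC_0W}=R_{ZC_0W}$.

The parts $\lambda\ell_0$ and $\ell_0\mu$ have the same stairs in the old and the new loop. All stairs of the first copy of $\ell_0$ are stairs of the whole loop, and they use the same set of rules as the stairs of $\ell$. Hence the new loop has type $\tau'$.

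(ii) Otherwise, write $\mu=\mu_1\mu_2$, where $\mu_1$ ends in the first configuration of height $|C_0W|$, say $qC_0W$. Then $q\in\operatorname{ex}(hC_0)=\operatorname{ex}(hC_0C)$. So there is a run $\mu_1'$ from $hC_0C$ to $q$. The run $\lambda\ell_0\ell\ell_0\mu_1'\mu_2$ is then a loop with the same final configuration as the old one.

All steps of the removed part $\ell_0\mu_1$ and of its replacement $\ell\ell_0\mu_1'$ start strictly above the subsequent configuration $qC_0W$. They are therefore not stairs, and they do not affect which other steps are stairs. Again the type is $\tau'$. ∎

### Proof of Lemma 9

The labels of loops at $h$ of type $\tau$ are accepted by a DPDA that simulates the machine from $h$. Its cell at height $k$ additionally records the exit relation of the stack beneath it. It also records the rules of those stairs of the run so far that start at height at most $k$. A rule that does not pop is added to the set in the top cell, and a newly pushed cell receives a copy of the resulting set. The top cell thus displays the type of the run so far. The DPDA accepts when the head is $h$, the type is $\tau$, and a letter has been read. By (F2), we obtain a DPDA $\mathcal B$ of elementary size for $P_{h,\tau}$.

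Let $G=P_{h,\tau}\cdot u$ be a core. Consider the accepting computations of $\mathcal B$ on the words $uw$ with $\varepsilon\ne w\in G$. Among the configurations that occur in them once $u$ has been read, choose one of least height. Call it $d$, and let $uw_0$ be the word read on reaching it.

By determinism, the nonempty words accepted from $d$ are exactly the nonempty words of the core $G\cdot w_0$. By minimality, their accepting computations never go below $d$. Hence $G\cdot w_0$ agrees, except possibly on $\varepsilon$, with the language accepted from the head of $d$ alone. That language is therefore regular, and (F1) bounds the number of residuals of $G\cdot w_0$. One of these residuals is $G$.

Summing this bound over all $h$, all $\tau$ and all heads of $\mathcal B$ proves the claim. ∎

### Proof of Proposition 11

We need an auxiliary statement, which finds a single loop type that accommodates all of $F(e)$.

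**Lemma 15.** *Let $(\rho,e)$ be a pair and $L(d)=\rho$. Then there are a run $d\xrightarrow{x}hW$ with $x\in F(e)$, and a loop $\ell_0$ at $h$ of idempotent type $\tau$ with label $m_0=yvz$, such that for $r=e\eta(x)$,*
$$r\eta(y)=e,\qquad \eta(v)=e,\qquad r\eta(m_0)=r,\qquad m_0F(r)\subseteq P_{h,\tau}.$$

*Proof.* A *position* is a tuple $(c,e\eta(w))$ with $d\xrightarrow{w}c$ and $w\in F(e)$. A *continuation* of a position $(c,r)$ is a finite run from $c$ with label in $F(r)$; it leads to another position. For $w\in F(e)$, the residual $\rho\cdot w$ has $\rho$ as a residual and so is nonempty. Hence every word of $F(r)$ labels a continuation of $(c,r)$.

Call a position *stable* if no continuation leads to a lower configuration. From every position one can reach a stable one, by minimizing the height. Assign to each position the set of all $(h,r)$ such that some stable position $(hW,r)$ is reachable from it. Choose a position for which this set is minimal, and continue it to a stable position $(hW,r)$. This defines $x$.

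By minimality, every continuation of $(hW,r)$ can be prolonged to one that ends in a position with head $h$ and second component $r$. By stability, the prolonged run does not touch $W$. Call a loop at $h$ an *$r$-loop* if its label $m$ satisfies $r\eta(m)=r$. We have shown that every word of $F(r)$ is a prefix of the label of an $r$-loop.

The types of $r$-loops form a finite semigroup $T$. Choose $y,v$ with $r\eta(y)=e=\eta(v)$. Then $yv\in F(r)$, so some $r$-loop has a label beginning with $yv$. Append to it an $r$-loop whose type lies in the minimal ideal of $T$. Let $\ell_0$ be a power of the result whose type $\tau$ is idempotent.

Finally, let $w\in F(r)$, and let $\ell$ be an $r$-loop whose label begins with $w$. By (F4), some power of $\ell_0\ell\ell_0$ has type $\tau$. Hence $m_0w\in P_{h,\tau}$. ∎

We now prove the second assertion of the proposition. For the first, omit all references to $\pi'$, and let $d$ below be any reachable configuration with $L(d)=\rho$.

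There are finitely many pairs. We may therefore assume that $\pi=(\rho,e)$ is maximal among the pairs of its sign below $\pi'=(\rho',e')$, and show that $\pi$ itself is realized.

*(i) Entering the outer loop.* Let $h'W'$, $\tau'$ and $u'$ realize $\pi'$. Write $e'=set$ with $\rho'\cdot s=\rho$, and choose a word $x'$ with $\eta(x')=se$. If $e\eta(ww')=e$, then $e'\eta(x'ww')t=e'$. Thus $x'F(e)\subseteq F(e')$, that is,
$$u'x'F(e)\subseteq P_{h',\tau'}. \tag{1}$$
We have $L(h'W')\cdot u'x'=\rho\ne\emptyset$. So there is a run $h'W'\xrightarrow{u'x'}d$, and $L(d)=\rho$.

Apply Lemma 15 to $d$, and let $\ell_0$ end in $hC_0$. Put $\rho_1=\rho\cdot r$. Then $hW$ is reachable, and
$$L(hW)=L(hC_0W)=\rho_1,\qquad \rho_1\cdot y=\rho .$$

*(ii) Constructing a larger pair.* Let $\ell$ be the concatenation of $\ell_0$ with finitely many further loops at $h$ of type $\tau$, one for each value that $\eta$ takes on the labels of such loops. Then $\ell$ has type $\tau$. Let $m$ be its label, and let it end in $hC$.

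Put $B=CC_0$ and $X=\operatorname{ex}(hC_0)$. Since $R_B=R_{C_0}$ is idempotent, $XR_B=X$. The run $(\ell\ell_0)^i$ leads from $hC_0W$ to $hC_0B^iW$, so all $qB^iW$ with $q\in X$ are reachable. By the two parts of Lemma 5, there is $p\ge1$ with
$$\rho_1\cdot(mm_0)^p=L(hC_0B^pW)=L(hC_0W)=\rho_1 .$$
Choose a positive multiple $n$ of $p$ such that $e_1=\eta((mm_0)^n)$ is idempotent. Then $\pi_1=(\rho_1,e_1)$ is a pair. Since $m$ begins with $yv$ and $\rho_1\cdot y=\rho$, we have $\pi\preceq\pi_1$.

*(iii) The signs agree.* Both $(mm_0)^\omega$ and $m_0^\omega$ label infinite concatenations of loops of type $\tau$. So either both belong to $\rho_1=L(hW)$ or neither does. Moreover, $m_0^\omega=y(vzy)^\omega$, and
$$\eta(vzy)=e\eta(zy)=r\eta(yvzy)=r\eta(y)=e .$$
As $\rho_1\cdot y=\rho$, the pairs $\pi_1$ and $\pi$ have the same sign.

*(iv) The new pair lies below $\pi'$.* Let $\lambda$ be the run from $h'W'$ to $hW$ constructed above. Its label is $u'x'x$. Since $xm_0^3\in F(e)$, inclusion (1) shows that the label of $\lambda\ell_0\ell_0$ is a proper prefix of a word in $P_{h',\tau'}$. By (det), $\lambda\ell_0\ell_0$ is an initial segment of a loop of type $\tau'$, executed above $W'$.

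Apply Lemma 7 with the loop $(\ell\ell_0)^n$ in place of $\ell$. It yields
$$x'xm_0(mm_0)^n\in P_{h',\tau'}\cdot u'=F(e').$$
Hence $e'\in s_1e_1S$ for $s_1=e'\eta(x'xm_0)$. Also $\rho'\cdot s_1=\rho_1$, so $\pi_1\preceq\pi'$.

*(v) Conclusion.* By maximality, $\pi_1\preceq\pi$, and so $e\in Se_1S$. Put $u=m_0yv$. Then $L(hW)\cdot u=\rho$, and Lemma 15 gives
$$P_{h,\tau}\cdot u\supseteq F(r)\cdot yv=F(e).$$
Conversely, let $uw\in P_{h,\tau}$. Then $vw$ is a factor of the label of a loop at $h$ of type $\tau$. By the choice of $\ell$, this implies $e_1\in S\eta(vw)S$. Hence $e\in Se\eta(w)S$, and (F4) gives $w\in F(e)$. Thus $P_{h,\tau}\cdot u=F(e)$, and $\pi$ is realized. ∎

### Proof of Theorem 12

We first record a standard conjugacy argument.

**Lemma 16.** *If $(\rho',e')\preceq(\rho,e)$ and the two signs differ, then $SeS\subsetneq Se'S$.*

*Proof.* Let $e=se't$ and $\rho\cdot s=\rho'$. The inclusion is clear, so suppose that $e'\in SeS$. Put $a=ese'$ and $b=e'te$. Then $ab=e$ and $\rho\cdot a=\rho'$. The element $f=ba$ is idempotent and satisfies $e'f=fe'=f$.

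Since $e=afb$, we have $e'\in Se'fS$. By (F4), $e'=ft'$ for some $t'$, whence $f=fe'=ft'=e'$. Choose words $u,v$ with images $a,b$. Then $\eta(uv)=e$, $\eta(vu)=e'$ and $(uv)^\omega=u(vu)^\omega$. So the signs agree, a contradiction. ∎

Let $\pi=\pi_0\preceq\dots\preceq\pi_n$ have alternating signs. Apply Proposition 11 to $\pi_n,\pi_{n-1},\dots,\pi_0$ in turn. We obtain realized pairs $\pi_0^*\preceq\dots\preceq\pi_n^*$, where $\pi_i^*\succeq\pi_i$ has the same sign as $\pi_i$.

By Lemma 16, the idempotents of the $\pi_i^*$ generate pairwise distinct ideals. Now $F(e)$ determines $SeS$: if $F(e)=F(e')$, then a word with image $e'$ lies in $F(e)$, so $e\in Se'S$, and vice versa. We have therefore found $n+1$ distinct cores, and $n<g$.

Next, the definition of rank gives
$$\pi\preceq\pi'\ \Longrightarrow\ \operatorname{rank}\pi\ge\operatorname{rank}\pi',\quad\text{strictly if the signs differ.} \tag{2}$$
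Taking $n=\operatorname{rank}\pi$ above, we conclude that every pair lies below a realized pair of the same sign *and the same rank*.

The first component of a triple in a signature is a nonempty residual of a core, hence a core. So there are at most $2g^2$ triples, and at most $2^{2g^2}$ signatures.

It remains to prove the criterion for $v^\omega\in\rho$. If $\rho=\emptyset$, then $\sigma(\rho)=\emptyset$, and the criterion holds. So let $\rho\ne\emptyset$. As cores are prefix-closed, we may replace $v$ by a power and assume that $f=\eta(v)$ is idempotent. Then $\pi_v=(\rho,f)$ is a pair.

Suppose that a triple arises from $\pi=(\rho',e)$ and $r$, and that $v^*\subseteq F(r)$. Then $e\in rS=rfS$ and $\rho'\cdot r=\rho$, so $\pi_v\preceq\pi$. By (2), the rank in the triple is at most that of $\pi_v$, and equality forces the signs to agree.

Equality is attained. Indeed, take a realized pair $(\rho',e)\succeq\pi_v$ of the same rank, say with $e=sft$ and $\rho'\cdot s=\rho$. Put $r=esf$. Then $rt=e$, so $rS=eS$. Moreover, $\rho'\cdot r=\rho$, and $rf=r$ gives $v^*\subseteq F(r)$.

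Thus the triples of largest rank exist and carry the sign of $\pi_v$. ∎

### Proof of Theorem 13

Let $D_q$ be the symmetric difference of $L(qV)$ and $L(qV')$. Take $q\in X$ and $w\in D_q$. By assumption 1, $w$ is accepted from exactly one of $qBV$ and $qBV'$. Its accepting run must therefore pop all of $B$. So $w=uw'$ with $qB\xrightarrow{u}q'$ and $q'\in X$. Using assumption 1 again,
$$L(qV)\cdot u=L(q'V),\qquad L(qV')\cdot u=L(q'V'),\qquad w'\in D_{q'} . \tag{3}$$

Suppose that some $D_{q_0}$ is nonempty. It is ω-regular, so it contains an ultimately periodic word $w_0$. Iterating the above step yields states $q_k\in X$ and words $w_k\in D_{q_k}$ with
$$w_{k-1}=u_kw_k,\qquad q_{k-1}B\xrightarrow{u_k}q_k .$$

No two consecutive words $u_k,u_{k+1}$ are both empty. Indeed, if $u_k=\varepsilon$, then $\{q_{k-1}\}R_B=\{q_k\}$ by determinism. Idempotence gives $\{q_k\}R_B=\{q_k\}$, so $q_{k+1}=q_k$. If also $u_{k+1}=\varepsilon$, then $B$ is unguarded at $q_k$, and $D_{q_k}=\emptyset$ by assumption 3.

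Since $w_0$ has finitely many suffixes, there are $k$ and $l\ge k+2$ with $q_k=q_l$ and $w_k=w_l$. The word $v=u_{k+1}\cdots u_l$ is nonempty, and $w_k=v^\omega$. By (3), $v$ fixes both $L(q_kV)$ and $L(q_kV')$. These residuals have the same signature, so they agree on $v^\omega$ by Theorem 12. This contradicts $w_k\in D_{q_k}$. ∎

### Proof of Lemma 14

Let $c$ be a reachable configuration of least height $n$ with the given language, and fix a run to $c$ from the initial head. For $1\le k\le n$, let $h_kW_k$ be the last configuration of height $k$ in this run. Heights change by at most one in each step. So for $k\le l$, we can write $W_l=W_{lk}W_k$, and there is a run from $h_k$ to $h_lW_{lk}$.

Colour each index $k$ by $h_k$ together with the tuple $(\sigma(L(qW_k)))_{q\in Q}$, using a dummy value where $qW_k$ is unreachable. Colour each two-element set $\{k<l\}$ by the exit relation of $W_{lk}$. Suppose that
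$$n>|Q|\,|\Gamma|\,\bigl(2^{2g^2}+1\bigr)^{|Q|}\cdot 3\bigl(2^{|Q|^2}\bigr)! .$$
By the pigeonhole principle and Ramsey's theorem for triangles, there are $k<l<j$ of the same colour such that $W_{lk}$, $W_{jl}$ and $W_{jk}$ have the same exit relation $R$. As $W_{jk}=W_{jl}W_{lk}$, this relation is idempotent.

Put $V=W_k$ and $B=W_{lk}$. Write $c=c'BV$, and let $X=\operatorname{ex}(c')$. The stack of $c'$ ends in $W_{jl}$, so $XR=X$. Since $h_k=h_l$, the part of the run that pushes $B$ can be omitted or repeated. Hence all $c'B^iV$ are reachable, and so are all $qB^iV$ with $q\in X$.

Take $p$ from Lemma 5(2). We check the assumptions of Theorem 13 for $B^p$, $V$ and $V'=BV$.

1. The first holds by the choice of $p$.
2. The second holds because $k$ and $l$ have the same colour.
3. If $qB^p\xrightarrow{\varepsilon}q$, then $\{q\}R=\{q\}$ by determinism. The first part of this run is therefore a run $qB\xrightarrow{\varepsilon}q$, and so $L(qBV)=L(qV)$.

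Thus $L(qBV)=L(qV)$ for all $q\in X$. By Lemma 5(1), $L(c)=L(c'V)$, which contradicts the minimality of $n$. So $n$ is at most the displayed bound, which is elementary by Lemma 9. ∎

### Proof of Theorem 3 and Corollary 4

*The bound.* Let $L$ be ω-regular. Words act by $K\mapsto K\cdot w$ on the set consisting of the residuals of $L$, the cores and $\emptyset$. Let $\nu:\Sigma^+\to N$ be the morphism onto the resulting semigroup of transformations. By Lemmas 9 and 14, $|N|$ is bounded by an elementary function of the size of the machine.

For $s,e\in N$ with $se=s$ and $e^2=e$, call $\nu^{-1}(s)\,\nu^{-1}(e)^\omega$ a *block*. By Ramsey's theorem, the blocks cover $\Sigma^\omega$. An ultimately periodic word in this block has finitely many suffixes, so it can be written as $uv^\omega$ with $\nu(u)=s$ and $\nu(v)=e$.

The residual $L\cdot u$ is determined by $s$ and is fixed by $v$. For a core $G$, we have $v^*\subseteq G$ iff $G\cdot v\ne\emptyset$, because $e$ is idempotent and $G$ is prefix-closed. This condition is determined by $e$. By Theorem 12, either all ultimately periodic words of the block lie in $L$ or none does. By (F3), the block is then contained in $L$ or disjoint from it.

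Hence $L$ is a union of at most $|N|^2$ blocks, and it has a Büchi automaton with $O(|N|^3)$ states. This defines $b$.

*The algorithm.* We compare $L$ with each Büchi automaton that has at most $b(n)$ states. A single comparison is carried out as follows.

Add a fresh bottom symbol to the machine. Delete the rules of all heads that start an infinite $\varepsilon$-run, which are computable by (F2). At every head without an $\varepsilon$-rule, direct the missing letters to a rejecting sink that reads all further input. The language is unchanged. No infinite $\varepsilon$-run remains, since the head at a stair of such a run would itself start one. So every infinite word now labels exactly one run from the initial head.

Form the product with a deterministic Muller automaton for the candidate language [12]. By Lemma 2, we obtain a machine for the symmetric difference of the two languages.

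This machine accepts some word iff the head of some reachable configuration has a loop whose set of stair rules is accepting. Sufficiency follows by repeating the loop. For necessity, cut an accepting run at two late stairs with the same head, chosen so that a letter is read between them and the stairs between them use exactly the recurring stair rules. Reachability of a head and existence of a loop of a given type are emptiness problems for pushdown automata on finite words, the latter by the construction in the proof of Lemma 9. All these steps take elementary time.

*The corollary.* In case 1, split long pushes using $\varepsilon$-rules and apply Lemma 2. In case 2, use the theorem that every nondeterministic visibly pushdown Büchi automaton effectively has an equivalent deterministic one with a stair parity condition [10]; the latter is a machine in our sense. Finally, a language definable in linear temporal logic is ω-regular, and definability is decidable for a given Büchi automaton [5]. ∎
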